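\documentclass{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[round]{natbib}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bigO}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\sg}{\operatorname{SG}}
\newcommand{\sgk}{\sg^{(k)}}
\newcommand{\csgk}{\operatorname{CSG}^{(k)}}
\newcommand{\tZ}{\tilde{Z}}
\newcommand{\vd}{\boldsymbol{d}}
\newcommand{\vp}{\boldsymbol{p}}
\newcommand{\vq}{\boldsymbol{q}}
\newcommand{\vy}{\boldsymbol{y}}
\newcommand{\vz}{\boldsymbol{z}}

\begin{document}
\title{Uniform asymptotic expansion of regular and near-regular graphs}
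\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an asymptotic expansion for the number of $k$-regular graphs on $n$ vertices that is uniform in $1 \leq k \leq n-2$ and in the number $r$ of terms. The relative error is at most $(Cr/n)^r$ for an absolute constant $C$. This bound is optimal up to the value of $C$, and is exponentially small for the best $r$. The result extends the expansions of de Panafieu (2024) and of Isaev and McKay (2025), and proves a conjecture of Isaev (2025). We also treat connected regular graphs, and irregular degree sequences up to the threshold at which the formula of McKay and Wormald (1990) fails.
\end{abstract}

\section{Introduction}
\label{sec:introduction}

All graphs in this paper are simple and have labeled vertices. Let $\sg(\vd)$ be the number of graphs on $\{1,\ldots,n\}$ in which each vertex $v$ has degree $d_v$. When all the $d_v$ are equal to $k$, those graphs are \emph{$k$-regular} and their number is written $\sgk_n$. Set $N = n-1$ and $\lambda = k/N$.

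Our main result, Theorem~\ref{th:regular}, provides explicit polynomials $P_j$, of degree at most $j$ in the quantity $\frac1k + \frac1{N-k} - \frac4N \in [0,1]$, and an absolute constant $C$ such that
\begin{equation}
\label{eq:intro}
    \sgk_n = \sqrt2\, e^{1/4}
    \left(\lambda^\lambda (1-\lambda)^{1-\lambda}\right)^{\binom n2}
    \binom Nk^n
    \bigg( \sum_{j=0}^{r-1} \frac{P_j}{N^j} + \varepsilon \bigg),
    \qquad
    |\varepsilon| \leq \left(\frac{Cr}{n}\right)^r,
\end{equation}
for all $r \geq 1$ and all $1 \leq k \leq n-2$ with $nk$ even. Stopping at $r$ close to $n/(eC)$ determines $\sgk_n$ with a relative error exponentially small in $n$, whatever the degree. An expansion was previously known for fixed $k$ \citep{P24}, and for $\min(k,N-k)$ at least a fixed power of $n$ \citep{IM25}, in both cases with $r$ fixed. Corollary~\ref{th:conjecture} settles the conjecture of \citet{I25} on the full range of degrees, together with its analogue at every order.

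Theorem~\ref{th:general} extends the expansion to the degree sequences of mean $k \in [1,n-2]$ that satisfy
\[
    \max_v |d_v - k| \leq c\, n^{1/6} \sqrt{\min(k, N-k)}
\]
for a small constant $c$. The exponent $1/6$ is optimal, even for the main term. Theorem~\ref{th:connected} shows that \eqref{eq:intro} also counts connected $k$-regular graphs, as long as $r \leq (k+1)(k-2)/2$.

The rest of Section~\ref{sec:introduction} reviews earlier work and fixes the notation. Regular and near-regular graphs are the subject of Section~\ref{sec:regular}, and connected regular graphs that of Section~\ref{sec:connected}. The proofs are postponed to Section~\ref{sec:proofs}.

\subsection{Related work}

For fixed $k$, the main asymptotics of $\sgk_n$ is due to \citet{BC78} and \citet{B80}. \citet{MW90,MW91} treated $k = o(\sqrt n)$ and a dense range. They conjectured that a single formula for $\sg(\vd)$ holds at all densities, provided $\max_v |d_v-k| = o(n^\epsilon \sqrt{\min(k,N-k)})$ for some absolute $\epsilon > 0$. This was proved by \citet{LW24}. For mean degree in $[1,n-2]$, we obtain an independent proof and identify $1/6$ as the largest admissible $\epsilon$.

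\citet{P24} derived the complete expansion of $\sgk_n$ for fixed $k$, by the Laplace method in dimension $k$, and deduced the expansion for connected graphs. That paper asks for simpler expressions of the coefficients and for a combinatorial interpretation. Proposition~\ref{th:interpretation} offers an answer.

Set $\Lambda = \lambda(1-\lambda)$. \citet{IM25} proved that there are polynomials $p_j$ such that
\begin{equation}
\label{eq:IM}
    \sgk_n = \sqrt2
    \left(\lambda^\lambda (1-\lambda)^{1-\lambda}\right)^{\binom n2}
    \binom Nk^n
    \exp \bigg( \sum_{j=1}^m \frac{p_j(\Lambda)}{\Lambda^j n^{j-1}} + E_m \bigg),
\end{equation}
with $E_m = \bigO(\Lambda^{-m-1} n^{-m})$ for fixed $m$, provided $\min(k,N-k)$ is at least a fixed power of $n$. They computed $p_1, \ldots, p_7$. In the same range of densities, their general theorem counts subgraphs of a dense graph to any polynomial precision, in terms of cumulants of a function of an $n$-dimensional Gaussian vector. It allows degrees that vary much more than ours when $k$ is large. \citet[Section~2.3]{I25} conjectured that $E_7 = \bigO(k^{-3}(n-k)^{-3}n^{-1})$ uniformly for $1 \leq k \leq n-2$ (the factor $\sqrt2$ is missing from the printed conjecture). He also noted that the low order coefficients of $p_1, \ldots, p_7$ vanish, predicted $p_8(\Lambda) = \bigO(\Lambda^5)$, and asked for an explanation of this pattern.

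\paragraph{Which ingredients are borrowed?}
Our exact formula is an instance of the loop series of \citet{CC06}, which \citet{BCs20} applied to subgraphs with degree constraints. The use of power sums for regular graphs is classical \citep{G90}, and their Gaussian linearization appears in \citet{CP23} and \citet{EH24}. In the dense case we use a deformation of the integral of \citet{MW90}. Recovering a count from Taylor coefficients at an easy value of a parameter is in the spirit of \citet{Ba16}, although we need no zero-free region.

\paragraph{Why does one proof cover all degrees?}
We never evaluate an oscillating integral. The count is embedded as the value at $t=1$ of a polynomial $Z(t)$. For small $t$, this polynomial has an expansion with exponentially small error, for reasons that do not depend on the density. Integrals only serve to discard one of two symmetric saddle points, and to bound what remains by $e^{\bigO(n^{2/3})}$. Hadamard's three-lines theorem then carries the exponential precision to $t=1$, and this precision absorbs the crudeness of the bound.

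\subsection{Definitions and elementary properties}
\label{sec:def}

Unless stated otherwise, the constants in $\bigO$ and $\Theta$ are absolute, and $C$ is an absolute constant that may change from line to line. The letter $X$ denotes a standard real Gaussian variable.

\paragraph{Degree sequences.}
A \emph{degree sequence} is a vector $\vd \in \{0,\ldots,N\}^n$ with even sum $M = nk$ and mean $k \in [1,n-2]$, not necessarily an integer. With $\lambda = k/N$ and $\Lambda = \lambda(1-\lambda)$ as before, its parameters are
\[
    h = N\Lambda, \quad
    g = \frac{1-2\lambda}{\sqrt h}, \quad
    \delta_v = \frac{d_v-k}{\sqrt h}, \quad
    \sigma_j = \frac1n \sum_v \delta_v^j, \quad
    \Delta = \max(1, |\delta_1|, \ldots, |\delta_n|).
\]
Thus $\sigma_0 = 1$, $\sigma_1 = 0$, $h \geq 1/2$ and $g^2 = \frac1k + \frac1{N-k} - \frac4N$. Bounding the convex function $|d-k|$ by its chord on $[0,N]$ gives $\frac1n \sum_v |d_v-k| \leq 2h$. Hence, for $j \geq 2$,
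\begin{equation}
\label{eq:parameters}
    |g| \leq 1, \qquad |\sigma_j| \leq \Delta^j, \qquad |g \sigma_j| \leq 2\Delta^{j-1}.
\end{equation}
Writing $\lambda_v = d_v/N$ and $\Lambda_v = \lambda_v(1-\lambda_v)$, we also have
\begin{equation}
\label{eq:Lambda}
    \Lambda_v/\Lambda = 1 + g\delta_v - \delta_v^2/N,
    \qquad \text{so} \qquad
    \sum_v \Lambda_v \leq n\Lambda.
\end{equation}
The quantity to be expanded is the number $W(\vd)$ defined by
\[
    \sg(\vd) = W(\vd) \sqrt2\, e^{(1-\sigma_2^2)/4}
    \left(\lambda^\lambda (1-\lambda)^{1-\lambda}\right)^{\binom n2}
    \prod_v \binom N{d_v}.
\]
The formula of McKay and Wormald has $n\sigma_2/N$ in place of $\sigma_2$. When $\Delta^4 = o(n)$, it is equivalent to $W(\vd) \to 1$.

\paragraph{Hadamard product.}
In the variables $\vq = (q_1,q_2,\ldots)$, the monomial $\vq^\nu$ has \emph{weight} $\sum_j j\nu_j$. For a polynomial $A$ and a formal series $B$, or the reverse, we write
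\[
    A \odot B = \sum_\nu \Big( \prod_j \nu_j! \Big) [\vq^\nu]A \; [\vq^\nu]B.
\]
This is the exponential Hadamard product used in \citet{P24}, evaluated at $1$. It satisfies $A \odot e^{\sum_j p_j q_j} = A(\vp)$. We apply it, one power of $t$ at a time, to
\[
    G_t(\vq) = \exp \bigg( \sum_{j \geq 1} \frac{(-1)^{j+1} t^j}{2j} (q_j^2 - q_{2j}) \bigg).
\]
The polynomial $[t^\ell] G_t$ is homogeneous of weight $2\ell$. Taking logarithms shows that
\begin{equation}
\label{eq:G}
    \prod_{u<v} (1 + t w_u w_v) = G_t \Big( \sum_v w_v, \sum_v w_v^2, \ldots \Big).
\end{equation}

\paragraph{Complex analysis.}
Besides Cauchy's inequality, we use three standard facts. First, for any complex $z$,
\begin{equation}
\label{eq:log}
    \log |1+z| \leq (|1+z|^2 - 1)/2 = \Real z + |z|^2/2.
\end{equation}
Second, a polynomial of degree at most $d$ bounded by $B$ on $|z| = a$ is bounded by $B(b/a)^d$ on $|z| \leq b$, for any $b \geq a$ (\emph{polynomial growth}). Third, let $\Psi$ be analytic and bounded by $B$ on the strip $a \leq \Real \zeta \leq b$, and bounded by $\varepsilon B$ on the line $\Real \zeta = b$. Then $|\Psi(\zeta)| \leq B \varepsilon^{(\Real \zeta - a)/(b-a)}$ on the strip (\emph{three-lines theorem}).

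\section{Regular graphs}
\label{sec:regular}

We work with an arbitrary degree sequence. Regular graphs correspond to $\Delta = 1$ and $\delta_v = \sigma_j = 0$ for all $v$ and all $j \geq 1$.

Let each vertex $u$ independently choose a uniform set of $d_u$ other vertices. Let $Y_{uv}$ be the indicator that $u$ chooses $v$, and define
\[
    \xi_{uv} = \frac{Y_{uv} - \lambda}{\sqrt\Lambda},
    \qquad
    Z(t) = \E \prod_{u<v} (1 + t \xi_{uv} \xi_{vu}).
\]
Define the functions $m_j = m_j(x,g,\delta)$ by $m_0 = 1$, $m_1 = 0$ and
\begin{equation}
\label{eq:m}
    (1 - jx)\, m_{j+1} = -j \left( (g - 2x\delta)\, m_j + (1 + g\delta - x\delta^2)\, m_{j-1} \right).
\end{equation}
We always write $x = s^2$ and $w_v = s(\delta_v + y_v)$, where the $y_v$ are formal variables. The linear map $\cL$ sends $\prod_v y_v^{j_v}$ to $\prod_v m_{j_v}(x,g,\delta_v)$.

\begin{proposition}
\label{th:exact}
For any degree sequence, with $s = N^{-1/2}$,
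\[
    Z(1) = \sqrt2\, e^{(1-\sigma_2^2)/4}\, W(\vd)
    \qquad \text{and} \qquad
    Z(t) = \cL \prod_{u<v} (1 + t w_u w_v).
\]
\end{proposition}

\subsection{Formal expansion}
\label{sec:formal}

We now regard $s, g, \sigma_2, \sigma_3, \ldots$ as formal variables. Let $\langle \cdot \rangle$ be the linear map sending $\delta^j$ to $\sigma_j$, where $\sigma_0 = 1$ and $\sigma_1 = 0$. With $\cL$ acting on a single pair $(\delta,y)$, define
\[
    \Phi_\delta = \cL \exp \bigg( s y q_1 + \sum_{j \geq 2} s^j (\delta+y)^j q_j \bigg),
    \qquad
    K = \Big(1 + \frac1x\Big) \langle \log \Phi_\delta \rangle,
    \qquad
    \tZ_\ell(x) = [t^\ell] G_t \odot e^K.
\]
The series $\Phi_\delta - 1$ has no term of weight less than $2$, and its part of weight $J$ carries the factor $s^J$. So $K = \sum_{i \geq 0} K_i s^i$ is a power series in $s$, with $K_0 = (\sigma_2-1) q_2 - q_1^2/2$. Moreover, $\tZ_\ell$ is a polynomial in $g$, the $\sigma_j$, $x$ and the $(1-jx)^{-1}$ for $j < 2\ell$. The coefficients of our expansion are $P_r = P_r(1)$, where
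\begin{align*}
    F(t) &= (1+t)^{-1/2} \exp \left( - \frac{(\sigma_2-1) t}{2} - \frac{(\sigma_2-1)^2 t^2}{4} \right),
\\
    \hat G_t(\vq) &= G_t(\vq) \exp \left( - \frac{t^2 q_1^2}{2(1+t)} - \frac{(\sigma_2-1) t^2 q_2}{2} \right),
\\
    P_r(t) &= \hat G_t \odot [s^{2r}] e^{K - K_0}.
\end{align*}
The \emph{height} of the monomial $g^a \sigma_{j_1} \cdots \sigma_{j_b}$ is $H = j_1 + \cdots + j_b - \min(a,b)$. By \eqref{eq:parameters}, its absolute value at a degree sequence is at most $2^a \Delta^H$. The height of a polynomial is the largest height of its monomials. The height of a product is at most the sum of the heights of the factors.

\begin{lemma}
\label{th:formal}
\begin{enumerate}
\item[(a)] For any degree sequence and $\ell \leq N/2$, we have $[t^\ell] Z(t) = \tZ_\ell(1/N)$.
\item[(b)] For all $r$, we have $\sum_\ell t^\ell [x^r] \tZ_\ell(x) = F(t) P_r(t)$.
\item[(c)] The function $(1+t)^{3r} P_r(t)$ is a polynomial in $t, g, \sigma_2, \ldots, \sigma_{2r+2}$ with rational coefficients. It has degree at most $9r$ in $t$, degree at most $2r$ in $g$, and height at most $6r$. When $\sigma_2 = \sigma_3 = \cdots = 0$, it is even in $g$.
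\end{enumerate}
\end{lemma}

Since we will keep a number of terms growing with $n$, we need bounds that are explicit in $r$.

\begin{lemma}
\label{th:coefficients}
There is an absolute constant $C_1 \geq 1$ such that, for any degree sequence and all $r \geq 0$,
\begin{align}
\label{eq:Zbound}
    |[x^r] \tZ_\ell(x)| &\leq \left( 4\Delta^2 (\ell + \Delta^4) \right)^r e^{C_1 (\ell + \Delta^4)}
    && \text{for } \ell \geq 1,
\\
\label{eq:Pbound}
    |P_r(t)| &\leq \left( C_1 \Delta^2 (r + \Delta^4) \right)^r
    && \text{for } |t| \leq 2,\ \Real t \geq -1/2.
\end{align}
\end{lemma}

\subsection{Separation of the saddle points}
\label{sec:separation}

Formally, Lemma~\ref{th:formal} suggests $Z(1) \sim F(1) = e^{(1-\sigma_2^2)/4}/\sqrt2$, which is half of the correct value. The other half comes from a second saddle point, which reflects the parity of $M$ and is invisible for small $t$. The next lemma removes it.

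\begin{lemma}
\label{th:separation}
There is an absolute constant $c_0 > 0$ with the following property. For any degree sequence with $\Delta^6 \leq c_0 n$, there is a function $Z_+$, analytic on $\Real t > 0$, such that $Z(1) = 2 Z_+(1)$ and
\begin{enumerate}
\item[(i)] $|Z(t)| \leq e^{\bigO(n^{2/3})}$ for $|t| \leq 1/12$,
\item[(ii)] $|t Z_+(t)| \leq e^{\bigO(n^{2/3})}$ for $\Real(1/t) \geq 4/5$,
\item[(iii)] $|t (Z(t) - Z_+(t))| \leq e^{-n/2}$ for $\Real(1/t) \geq 2$.
\end{enumerate}
\end{lemma}

\subsection{Asymptotic expansion of regular and near-regular graphs}
\label{sec:expansion}

The three lemmas and the three-lines theorem give the expansion in its general form.

\begin{theorem}
\label{th:general}
There are absolute constants $c, C > 0$ such that, for any degree sequence with $\Delta^6 \leq cn$ and any $r \geq 1$,
\[
    \bigg| W(\vd) - \sum_{j=0}^{r-1} \frac{P_j}{N^j} \bigg|
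    \leq \left( \frac{C (r\Delta^2 + \Delta^6)}{n} \right)^r.
\]
\end{theorem}

For regular graphs, no hypothesis remains.

\begin{theorem}
\label{th:regular}
Set $\sigma_2 = \sigma_3 = \cdots = 0$. Then $P_j$ is a polynomial in $g^2 = \frac1k + \frac1{N-k} - \frac4N$ of degree at most $j$, with rational coefficients. There is an absolute constant $C$ such that \eqref{eq:intro} holds for all $r \geq 1$ and all $1 \leq k \leq n-2$ with $nk$ even.
\end{theorem}

The bound on the degree of $P_j$ explains the cancellations observed by Isaev.

\begin{corollary}
\label{th:conjecture}
For each $j$, the polynomial $p_j(\Lambda)$ in \eqref{eq:IM} is divisible by $\Lambda^{\lfloor j/2 \rfloor + 1}$. For each fixed $m \geq 1$, uniformly for $1 \leq k \leq n-2$ with $nk$ even,
\[
    E_m = \bigO_m \big( \Lambda^{-\lfloor m/2 \rfloor} n^{-m} \big).
\]
In particular, $E_7 = \bigO(k^{-3} (n-k)^{-3} n^{-1})$.
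\end{corollary}

Neither the factor $r^r$ nor the exponent $6$ can be improved.

\begin{proposition}
\label{th:optimal}
\begin{enumerate}
\item[(a)] Theorem~\ref{th:regular} becomes false, already for $k=1$, if $C$ is replaced by a function of $r$ that tends to $0$.
\item[(b)] For every small enough $\eta > 0$, there are degree sequences with $n \to \infty$ and $\Delta^6 \sim \eta n$ for which $W(\vd)$ does not tend to $1$.
\end{enumerate}
\end{proposition}

Finally, the coefficients have a combinatorial meaning. Call \emph{core} a graph, possibly empty, with no vertex of degree less than $2$. A core with $p$ vertices and $\ell$ edges has \emph{excess} $\ell - p \geq 0$.

\begin{proposition}
\label{th:interpretation}
In the regular case,
\[
    \sum_{r \geq 0} F(t) P_r(t) x^r
    = \sum_{\text{cores}} \frac{t^\ell x^{\ell-p}}{p!}
    \prod_{i=0}^{p-1} (1 + x - ix)
    \prod_{v=1}^p m_{\deg v}(x,g,0).
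\]
Thus $e^{1/4} P_r/\sqrt2$ is the Abel sum, as $t \to 1^-$, of a weighted count of the cores of excess at most $r$.
\end{proposition}

\subsection{Computations and numerical experiment}
\label{sec:numerical}

We have $P_0 = 1$, and $P_1 = \hat G_1 \odot (K_2 + K_1^2/2)$ can be computed by hand. At $x = 0$, the recurrence gives
\[
    m_2 = -(1+g\delta), \qquad
    m_3 = 2g(1+g\delta), \qquad
    m_4 = 3(1+g\delta)^2 - 6g^2(1+g\delta),
\]
and for general $x$ it gives $\langle m_2 \rangle = -(1-x\sigma_2)/(1-x)$. It follows that
\begin{align}
\label{eq:K1}
    K_1 ={}& (\sigma_3 - 3g\sigma_2 + 2g) q_3 + 2g(1-\sigma_2) q_1 q_2 + g q_1^3/3,
\\
\label{eq:K2}
    K_2 ={}& (1 - 2\sigma_2 - 2g\sigma_3 + 5g^2\sigma_2 - 3g^2) q_2^2
    + 2(\sigma_2-1) q_2 + (\sigma_2-2) q_1^2/2
\\ \nonumber
    &+ (3 - 6\sigma_2 + \sigma_4 - 6g\sigma_3 + 11g^2\sigma_2 - 6g^2) q_4
    + (1 + 3g^2\sigma_2 - 3g^2) q_1^2 q_2
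\\ \nonumber
    &+ 3(1 - \sigma_2 - g\sigma_3 + 3g^2\sigma_2 - 2g^2) q_1 q_3 - g^2 q_1^4/4.
\end{align}
The product with $\hat G_1$ treats $q_1, \ldots, q_4$ as independent formal Gaussian variables, with means $0, -\frac{\sigma_2}2, 0, \frac14$ and variances $\frac12, -\frac12, \frac13, -\frac14$. Therefore
\begin{equation}
\label{eq:P1}
\begin{split}
    P_1 ={}& -\frac14 + \frac{\sigma_2}2 - \frac{3\sigma_2^2}4 - \frac{\sigma_2^3}2 + \frac{\sigma_3^2}6 + \frac{\sigma_4}4
\\
    &+ g\sigma_3 \left( \frac16 - \sigma_2 - \frac{\sigma_2^2}2 \right)
    + g^2 \left( \frac1{12} - \frac{\sigma_2}4 + \frac{3\sigma_2^3}4 + \frac{\sigma_2^4}4 \right).
\end{split}
\end{equation}
For regular graphs, $P_1 = (g^2-3)/12$. Fixing $k$ and expanding the prefactor of \eqref{eq:intro}, we recover the relative correction $-(k^4 - 2k^2 + 3k - 1)/(12kn)$ found by \citet{P24}. The table below compares two terms of the expansion with the exact values for $n = 10$ (sequences A001147, A001205, A002829 and A005815 of the On-Line Encyclopedia of Integer Sequences).
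\[
\begin{array}{c|cccc}
    k & 1 & 2 & 3 & 4 \\ \hline
    \sgk_{10} & 945 & 286884 & 11180820 & 66462606 \\
    W & 0.9800 & 0.9722 & 0.9686 & 0.9666 \\
    1 + P_1/N & 0.9785 & 0.9741 & 0.9727 & 0.9723
\end{array}
\]

\section{Connected regular graphs}
\label{sec:connected}

Let $\csgk_n$ count the connected $k$-regular graphs on $n$ vertices. For fixed $k \geq 3$, \citet{P24} proved that the proportion of disconnected graphs has exact order $n^{-(k+1)(k-2)/2}$. The upper bound has a version uniform in $k$.

\begin{theorem}
\label{th:connected}
Uniformly for $3 \leq k \leq n-2$ with $nk$ even,
\[
    \csgk_n = \sgk_n \bigg( 1 - \bigO \bigg( \binom n{k+1}^{-(k-2)/2} \bigg) \bigg).
\]
Moreover, for a suitable absolute constant $C$, the expansion \eqref{eq:intro} holds with $\csgk_n$ in place of $\sgk_n$ for all $1 \leq r \leq (k+1)(k-2)/2$.
\end{theorem}

By the result for fixed $k$, this range of $r$ cannot be extended.

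\section{Proofs}
\label{sec:proofs}

\subsection{Proofs of Section~\ref{sec:regular}}

\begin{proof}[Proof of Proposition~\ref{th:exact}]
The factor $1 + \xi_{uv}\xi_{vu}$ equals $1/\lambda$ if $Y_{uv} = Y_{vu} = 1$, equals $1/(1-\lambda)$ if $Y_{uv} = Y_{vu} = 0$, and vanishes otherwise. So the choices contributing to $Z(1)$ are the graphs with degrees $\vd$. Each has probability $\prod_v \binom N{d_v}^{-1}$ and $\lambda \binom n2$ edges, which proves the first identity.

Fix $u$ and set $\eta_v = \sqrt{N/\Lambda}\, (Y_{uv} - \lambda_u)$ for $v \neq u$. Then $\xi_{uv} = s(\delta_u + \eta_v)$ and $\sum_v \eta_v = 0$. Since $Y_{uv}^2 = Y_{uv}$, Equation~\eqref{eq:Lambda} gives
\[
    x \eta_v^2 = (g - 2x\delta_u) \eta_v + 1 + g\delta_u - x\delta_u^2.
\]
Multiply $\sum_v \eta_v = 0$ by a product of $j < N$ distinct $\eta_v$ and take expectations. This yields the recurrence \eqref{eq:m}, so a product of $j \leq N$ distinct $\eta_v$ has expectation $m_j(x,g,\delta_u)$. A product of $j$ distinct $\xi_{uv}$ then has expectation $\cL(w_u^j)$. The second identity follows by expanding both products over the subgraphs of the complete graph, because the vertices choose independently.
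\end{proof}

\subsubsection{Proofs of Section~\ref{sec:formal}}

\begin{proof}[Proof of Lemma~\ref{th:formal}]
(a) For any values $\delta_1, \ldots, \delta_p$, the definitions give
\begin{equation}
\label{eq:product}
    G_t \odot \prod_{v=1}^p \Phi_{\delta_v}
    = \cL\, G_t \Big( s \sum_v y_v, \sum_v w_v^2, \sum_v w_v^3, \ldots \Big).
\end{equation}
Take a degree sequence and $x = 1/N$. Then $1 + 1/x = n$, so $e^K$ and $\prod_v \Phi_{\delta_v}$ are defined and equal up to weight $N$. Since $s \sum_v y_v = \sum_v w_v$, the claim follows from \eqref{eq:G} and Proposition~\ref{th:exact}.

(b) We have $e^{K_0} = \E\, e^{iXq_1 + (\sigma_2-1) q_2}$. Computing a Gaussian integral, we find
\[
    G_t \odot \big( e^{K_0} e^{\sum_j p_j q_j} \big)
    = \E\, G_t(p_1 + iX, p_2 + \sigma_2 - 1, p_3, \ldots)
    = F(t) \hat G_t(\vp).
\]
Extracting coefficients in $\vp$ gives $G_t \odot (e^{K_0} Q) = F(t)\, \hat G_t \odot Q$ for every polynomial $Q$. We apply this to $Q = [s^{2r}] e^{K-K_0}$.

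(c) The monomials of $K_i$ have weights $J$ with $2 \leq J \leq i+2$ and $J \equiv i \pmod 2$. The coefficient of a monomial of weight $J$ in $\log \Phi_\delta$ is $s^J$ times a rational linear combination of products
\[
    \delta^b m_{j_1} \cdots m_{j_p},
    \qquad b + j_1 + \cdots + j_p = J, \quad j_1, \ldots, j_p \geq 2.
\]
By induction, for $j \geq 2$, the function $m_j$ has degree at most $j$ in $\delta$ and at most $j-1$ in $g$, and $[g^{j-1}] m_j$ is $\delta$ times a function of $x$ alone. So each product has degree at most $J$ in $\delta$. Its degree in $g$ is at most $J-2$, except for the term in $g^{J-1}$ of $m_J$, which $\langle \cdot \rangle$ sends to zero. Hence $K_i$ has degree at most $i$ in $g$, involves no $\sigma_j$ with $j > i+2$, and its coefficients of weight $J$ have height at most $J$.

We claim that $[\vq^\nu] K_i$ has height at most $3i - 2\nu_2$ for $i \geq 1$. This is clear when $J + 2\nu_2 \leq 3i$. As $2\nu_2 \leq J \leq i+2$, the only other cases are $q_1 q_2$ in $K_1$ and $q_2^2$ in $K_2$. Their coefficients are $\langle 2\delta m_2 + m_3 \rangle$ and $\frac12 \langle 4\delta^2 m_2 + 4\delta m_3 + m_4 - m_2^2 \rangle$ at $x=0$. They are displayed in \eqref{eq:K1} and \eqref{eq:K2}, and have heights $1$ and $2$, as required.

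Thus each monomial $\vq^\nu$ of $[s^{2r}] e^{K-K_0}$ has even weight at most $6r$. Its coefficient has degree at most $2r$ in $g$ and height at most $6r - 2\nu_2$. On the other hand, $[\vq^\nu] \hat G_t$ vanishes for odd $\nu_1$. For even $\nu_1$, it is $(t/(1+t))^{\nu_1/2}$ times a polynomial of degree at most $6r$ in $t$ and at most $\nu_2$ in $\sigma_2$. This proves the bounds on the degrees and the height. Finally, $m_j(x,-g,0) = (-1)^j m_j(x,g,0)$, so coefficients of even weight are even in $g$ in the regular case.
\end{proof}

Lemma~\ref{th:coefficients} will follow from a bound for complex values of the parameters.

\begin{lemma}
\label{th:polydisc}
Let $\ell \geq 1$, $D \geq 1$ and $L = \ell + D^4$. For complex values satisfying $|g| \leq 1/D$ and $|\sigma_j| \leq D^j$ for all $j$, we have $|[x^r] \tZ_\ell(x)| \leq (4L)^r e^{\bigO(L)}$ for all $r \geq 0$.
\end{lemma}

\begin{proof}
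The function $\tZ_\ell$ is analytic on $|x| \leq 1/(4L)$. So it suffices to prove $|\tZ_\ell(x)| \leq e^{\bigO(L)}$ for $|x| = 1/(4L)$.

\emph{Reduction to at most $\ell$ vertices.}
Let $\mu$ be the complex measure on the circle $|\delta| = 2D$ with density $\sum_j \sigma_j \delta^{-j}$ with respect to the uniform probability. Its total variation is at most $2$, and $\langle f \rangle = \int f \, d\mu$ for every polynomial $f(\delta)$. As $\Phi_\delta - 1$ only has terms of weight at least $2$, the series $e^K$ agrees up to weight $2\ell$ with
\[
    \sum_{j \leq \ell} [z^j] \exp \left( \Big(1 + \frac1x\Big) \int \log \big( 1 + z(\Phi_\delta - 1) \big) d\mu(\delta) \right).
\]
Expand the exponential, the logarithm and the powers of $\Phi_\delta - 1$. The result is an integral of products $\Phi_{\delta_1} \cdots \Phi_{\delta_p}$, with $p \leq \ell$ and $|\delta_v| = 2D$, against a complex measure of total variation at most
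\[
    \sum_{j \leq \ell} [z^j] (1-2z)^{-2(4L+1)} \leq 4^\ell\, 2^{8L+2}.
\]
It remains to bound the contribution of one product by $e^{\bigO(L)}$. By \eqref{eq:G} and \eqref{eq:product}, this contribution is $\cL [t^\ell] \Gamma$, where
\[
    \Gamma(t,\vy) = \exp \bigg( \frac t2 \Big( s \sum_v y_v \Big)^2 - \frac t2 \sum_v w_v^2 \bigg)
    \prod_{u<v} (1 + t w_u w_v) e^{-t w_u w_v}.
\]
The polynomial $[t^\ell] \Gamma$ has degree at most $2\ell$ in at most $\ell$ variables $y_v$. So it has at most $2^{3\ell}$ monomials, and we bound each of them separately.

\emph{One monomial.}
For $j < 2\ell$ we have $|jx| \leq 1/2$. Also $|g - 2x\delta| \leq 2/D$ and $|1 + g\delta - x\delta^2| \leq 4$. Hence $|m_{j+1}| \leq 4j|m_j|/D + 8j|m_{j-1}|$, and by induction
\[
    |m_j| \leq \rho_j^{\,j} \quad \text{for } j \leq 2\ell,
    \qquad \text{where } \rho_j = 8 (\sqrt j + j/D).
\]
By Cauchy's inequality, the contribution of $\vy^\alpha$ is at most the maximum of $|\Gamma|$ for $|t| = 1$ and $|y_v| = \rho_{\alpha_v}$. There we have $|w_v| \leq a_v + b_v$, with $a_v = |s|(2D + 8\sqrt{\alpha_v})$ and $b_v = 8|s|\alpha_v/D$. From $p \leq \ell$ and $\sum_v \alpha_v \leq 2\ell$, we get
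\[
    \sum_v a_v^2 = \bigO(D^2), \quad
    \sum_v a_v = \bigO(D\sqrt L), \quad
    \sum_v b_v = \bigO(\sqrt L/D), \quad
    \sum_v |s y_v| = \bigO(\sqrt L).
\]
So the first factor of $\Gamma$ is at most $e^{\bigO(L)}$ in absolute value. By \eqref{eq:log}, $\log |(1+z)e^{-z}| \leq \min(|z|^2/2, 2|z|)$, which is at most $2a^2 + 4b$ whenever $|z| \leq a+b$ with $a,b \geq 0$. We use this with $a = a_u a_v$ and $b = a_u b_v + b_u a_v + b_u b_v$. The logarithm of the absolute value of the product over $u<v$ is then at most
\[
    \Big( \sum_v a_v^2 \Big)^2 + 4 \sum_u b_u \sum_v (a_v + b_v) = \bigO(D^4 + L) = \bigO(L).
    \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{th:coefficients}]
By Lemma~\ref{th:formal}, $[x^r] \tZ_\ell$ has degree at most $2r$ in $g$. So \eqref{eq:Zbound} follows from Lemma~\ref{th:polydisc} with $D = \Delta$, by polynomial growth from $|g| = 1/\Delta$ to $|g| \leq 1$.

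For \eqref{eq:Pbound}, assume $r \geq 1$ and take $D = \min(\Delta, r^{1/4})$. On the polydisc of Lemma~\ref{th:polydisc}, the inequality $(4L)^r \leq r!\, e^{4L}$ gives $|[x^r] \tZ_\ell| \leq r!\, e^{\bigO(\ell + r)}$. Sum over $\ell$ for $t$ on a circle of small absolute radius, where $|F(t)|^{-1} \leq e^{\bigO(D^4)} \leq e^{\bigO(r)}$. By Lemma~\ref{th:formal}(b), we obtain
\[
    |(1+t)^{3r} P_r(t)| \leq (Cr)^r.
\]
This extends to $|t| \leq 2$ by polynomial growth. Hence $|P_r(t)| \leq (Cr)^r$ on the polydisc, for the values of $t$ in \eqref{eq:Pbound}.

Consider a monomial $g^a \sigma_{j_1} \cdots \sigma_{j_b}$ of $P_r(t)$, of height $H$. We have $a \leq 2r$ and $H \leq 6r$. By Cauchy's inequality, its coefficient is at most $(Cr)^r D^{a - j_1 - \cdots - j_b} \leq (Cr)^r D^{2r-H}$ in absolute value. At the parameters of the degree sequence, it therefore contributes at most
\[
    (4Cr)^r D^{2r} (\Delta/D)^{6r} = \big( 4C \max(r\Delta^2, \Delta^6) \big)^r.
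\]
There are $e^{\bigO(r)}$ monomials, because $j_1 + \cdots + j_b \leq H + a \leq 8r$.
\end{proof}

\subsubsection{Proofs of Section~\ref{sec:separation}}

Taking $c_0$ small forces $n$ to be large and $\Delta^4 \leq n^{2/3}$. The construction of $Z_+$ depends on the density.

\begin{proof}[Proof of Lemma~\ref{th:separation} when $h \geq n^{1/3}$]
We have $|g\delta_v| \leq c_0^{1/6}$, so $\Lambda_v \geq \Lambda/2$ by \eqref{eq:Lambda}. The $Y_{uv}$ are distributed as independent Bernoulli variables of parameters $\lambda_u$, conditioned on $\sum_v Y_{uv} = d_u$ for each $u$. By Stirling's formula, the condition at $u$ has probability $b_u = (2\pi N\Lambda_u)^{-1/2} e^{\bigO(1/h)}$. Fourier inversion gives
\[
    Z(t) = \int_{[-\pi,\pi]^n} e^{-i \sum_v d_v \theta_v} \prod_{u<v} f_{uv} \; d\tau,
    \qquad
    d\tau = \prod_v \frac{d\theta_v}{2\pi b_v},
\]
where $f_{uv} = \phi_u \phi_v + t \psi_u \psi_v$ and
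\[
    \phi_v = 1 - \lambda_v + \lambda_v e^{i\theta_v},
    \qquad
    \psi_v = \frac{(1-\lambda) \lambda_v e^{i\theta_v} - \lambda (1-\lambda_v)}{\sqrt\Lambda}.
\]
Set
\[
    c_v = \Lambda_v (1 - \cos\theta_v), \qquad
    U = \sum_v c_v, \qquad
    V = \frac1{\sqrt\Lambda} \sum_v \Lambda_v \sin\theta_v, \qquad
    S = \sum_v \Lambda_v.
\]
Then $0 \leq U \leq 2S$ and $12 \leq S \leq n\Lambda$. Let $Z_+(t)$ be the same integral restricted to $U < S$. At $t=1$,
\[
    f_{uv} = \frac{(1-\lambda_u)(1-\lambda_v)}{1-\lambda} + \frac{\lambda_u \lambda_v}{\lambda} e^{i(\theta_u + \theta_v)}.
\]
As $M$ is even, adding $\pi$ to every $\theta_v$ then preserves the integrand. It changes $U$ into $2S - U$, so $Z(1) = 2Z_+(1)$.

\emph{Bound on the integrand.}
We treat the three estimates together. The domain of integration is the whole torus for (i), the set $U < S$ for (ii), and the set $U \geq S$ for (iii). Put $T = 5/4$ for (ii), and $T = 1/2$ for (i) and (iii). In all cases $|t| \leq T$, and for every complex $\omega$,
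\begin{equation}
\label{eq:omega}
    \Real(t\omega^2) \leq T (\Real\omega)^2 + (\Imag\omega)^2/12.
\end{equation}
This is clear for (i). For (ii) and (iii), the maximum of the left-hand side over $\Imag\omega$ is $(\Real\omega)^2/\Real(1/t)$.

Direct computation gives
\[
    |\phi_v|^2 = 1 - 2c_v, \qquad
    |\psi_v|^2 = 2c_v + \frac{\delta_v^2}N, \qquad
    \omega := \sum_v \psi_v \overline{\phi_v} = - \frac{1-2\lambda}{\sqrt\Lambda} U + iV.
\]
Summing over all ordered pairs, including $u=v$, we get
\[
    \sum_{u,v} |f_{uv}|^2 = (n-2U)^2 + 2\Real(t\omega^2) + |t|^2 (2U + n\sigma_2/N)^2.
\]
On the diagonal, $1 - |f_{vv}|^2 \leq 4c_v + 2T|\psi_v|^2$, and these bounds sum to $\bigO(U + \Delta^2)$. We apply \eqref{eq:log}, \eqref{eq:omega}, the identity $(1-2\lambda)^2 = 1 - 4\Lambda$ and the inequality $4\Lambda(1+T^2) + 2T(1-4\Lambda) \leq 1+T^2$, to obtain
\begin{equation}
\label{eq:integrand}
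    \log \prod_{u<v} |f_{uv}|
    \leq \frac14 \sum_{u \neq v} (|f_{uv}|^2 - 1)
    \leq -nU + \frac{1+T^2}{4\Lambda} U^2 + \frac{V^2}{24} + \bigO(\Delta^2 U + \Delta^4).
\end{equation}
On each of the three domains, $\frac{1+T^2}{4\Lambda} U \leq \frac{41}{64} n$. So the right-hand side is at most $-nU/3 + V^2/24 + \bigO(n^{2/3})$.

\emph{Integration.}
For $\alpha \in \{1/6, 1\}$, we claim that
\begin{equation}
\label{eq:integral}
    \int e^{-\alpha nU + V^2/24} d\tau \leq \alpha^{-n/2} e^{\bigO(n^{2/3})}.
\end{equation}
The Laplace method in dimension one gives $\frac1{2\pi} \int e^{-\alpha n c_v} d\theta_v = (2\pi\alpha n\Lambda_v)^{-1/2} e^{\bigO(1/h)}$. This proves \eqref{eq:integral} without the term in $V$. For $a > 0$ and real $b$, integrals over a period satisfy
\[
    \int e^{a\cos\theta + b\sin\theta} d\theta
    = \int e^{\sqrt{a^2+b^2} \cos\theta} d\theta
    \leq e^{b^2/(2a)} \int e^{a\cos\theta} d\theta.
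\]
Since $S \leq n\Lambda$, it follows that $\int e^{-\alpha nU + yV} d\tau \leq e^{y^2/(2\alpha)} \int e^{-\alpha nU} d\tau$ for real $y$. Take $y = X/\sqrt{12}$ and average over $X$. The term in $V$ then costs a factor at most $\E\, e^{X^2/4} = \sqrt2$, which proves the claim.

Where $U \geq 12$, we have $-nU/3 \leq -2n - nU/6$. So this part of the domain contributes at most $e^{-2n} 6^{n/2} e^{\bigO(n^{2/3})} \leq e^{-n}$, which proves (iii). Where $U < 12$, we have $U^2/\Lambda = \bigO(n^{2/3})$. By \eqref{eq:integrand} and \eqref{eq:integral} with $\alpha = 1$, this part contributes at most $e^{\bigO(n^{2/3})}$, which proves (i) and (ii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{th:separation} when $h < n^{1/3}$]
Replacing every $d_v$ with $N - d_v$, and every chosen set with its complement, changes the sign of all the $\xi_{uv}$. This preserves $Z(t)$, $h$ and $\Delta$. So we may assume $\lambda \leq 1/2$, which gives $h \leq k \leq 2h$. Set $\rho = 3(1 + \Delta/\sqrt k)$. Then $d_v \leq k\rho/3$ and $k\rho^2 = \bigO(n^{1/3})$. Marking each choice made by $v$ with $\lambda z_v$, we get
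\begin{gather*}
    Z(t) = \lambda^{-M} \prod_v \binom N{d_v}^{-1} [\vz^{\vd}] \prod_{u<v} f_{uv},
\\
    f_{uv} = 1 + \lambda \big( t + (1-t)(z_u + z_v) + t z_u z_v \big)
    + \lambda^2 \Big( \frac t{1-\lambda} + (1-t) z_u z_v \Big).
\end{gather*}
We use the submultiplicative norm $\| \sum_\alpha a_\alpha \vz^\alpha \| = \sum_\alpha |a_\alpha| \rho^{|\alpha|}$. For $|t| \leq 2$, we have $\|f_{uv} - 1\| = \bigO(\lambda\rho^2) = \bigO(n^{-2/3})$. So $\log f_{uv}$ differs from the term linear in $\lambda$ by $\bigO(\lambda^2\rho^4)$ in norm. Sum over the pairs $u<v$, put $p = \sum_v z_v$, and note that $\| \lambda \sum_{u<v} z_u z_v - kp^2/(2n) \| = \bigO(k\rho^2)$. We obtain
\[
    \prod_{u<v} f_{uv} = \exp \left( \frac{Mt}2 + k(1-t) p + \frac{kt}{2n} p^2 \right) Q_t(\vz),
    \qquad
    \|Q_t\| \leq e^{\bigO(k^2\rho^4)} = e^{\bigO(n^{2/3})}.
\]
The identity defines $Q_t$ for all $t$, and its coefficients are entire in $t$. For $\Real t > 0$, the exponential factor is the Gaussian integral
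\[
    \sqrt{\frac M{2\pi t}} \int_{\mathbb R} e^{-M(y-1)^2/(2t)} e^{M(1-y)} e^{kyp} \, dy.
\]
We extract the coefficient of $\vz^{\vd}$ under the integral. With $(d)_j = d(d-1)\cdots(d-j+1)$, this gives
\begin{equation}
\label{eq:sparse}
    Z(t) = \kappa \sqrt{\frac M{2\pi t}} \int_{\mathbb R} e^{-M(y-1)^2/(2t)} e^{M(1-y)} B_t(y) \, dy,
\end{equation}
where
\[
    \kappa = \prod_v \frac{N^{d_v}}{(N)_{d_v}} = e^{\bigO(\max_v d_v^2)} = e^{\bigO(n^{2/3})},
    \qquad
    B_t(y) = \sum_{\alpha \leq \vd} y^{M-|\alpha|} \, [\vz^\alpha] Q_t \prod_v \frac{(d_v)_{\alpha_v}}{k^{\alpha_v}}.
\]
Put $\hat y = \max(|y|, 1/3)$. Since $3d_v/k \leq \rho$, we have $|B_t(y)| \leq \hat y^M \|Q_t\|$ for all complex $y$.

Let $Z_+(t)$ be the part of \eqref{eq:sparse} where $y \geq 0$. The series $Q_1$ only has terms of even degree and $M$ is even, so $B_1$ is even. At $t=1$ the other factors of the integrand multiply to $e^{M(1-y^2)/2}$. Thus $Z(1) = 2Z_+(1)$.

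For $y \geq 0$ we have $\hat y e^{1-y} \leq 1$. Hence $|Z_+(t)| \leq |t|^{-1/2} e^{\bigO(n^{2/3})}$ when $\Real(1/t) \geq 4/5$, which proves (ii).

For $y \leq 0$ we have
\[
    -(y-1)^2 + 1 - y + \log \hat y \leq -y^2 - |y| + \hat y - 1 \leq -y^2 - 2/3.
\]
Hence $|Z(t) - Z_+(t)| \leq |t|^{-1/2} e^{-2M/3 + \bigO(n^{2/3})}$ when $\Real(1/t) \geq 2$. As $M \geq n$, this proves (iii).

For $t > 0$, Equation~\eqref{eq:sparse} reads $Z(t) = \kappa\, \E\, e^{M(1-y)} B_t(y)$ with $y = 1 + X\sqrt{t/M}$. Both sides are entire in $\sqrt t$, so this holds for all complex $t$. For complex $y$ we have $\hat y |e^{1-y}| \leq e^{|y-1|^2/2}$, by \eqref{eq:log} and the inequality $e^a/3 \leq e^{a^2/2}$ for real $a$. So $|Z(t)| \leq \kappa \|Q_t\|\, \E\, e^{|t|X^2/2}$, which proves (i).
\end{proof}

\subsubsection{Proofs of Section~\ref{sec:expansion}}

\begin{proof}[Proof of Theorem~\ref{th:general}]
Set $\epsilon = 1/(16C_1)$ and $R = \lfloor \epsilon N/\Delta^2 \rfloor$. The hypothesis gives $n/\Delta^2 \geq c^{-1/3} n^{2/3}$. By taking $c \leq c_0$ small, we can therefore make $R/n^{2/3}$ exceed any absolute constant. In particular, $\Delta^4 \leq R$. The numbers
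\[
    u_j = \big( C_1 \Delta^2 (j + \Delta^4)/N \big)^j
\]
satisfy $u_{j+1}/u_j \leq 2eC_1\epsilon \leq 1/2$ for $j < R$. By \eqref{eq:Pbound}, the function
\[
    A(t) = F(t) \sum_{j<R} P_j(t) N^{-j}
\]
is then bounded by $2|F(t)| \leq e^{\bigO(n^{2/3})}$ for $|t| \leq 2$ and $\Real t \geq -1/2$.

\emph{Small $t$.}
We have $Z(0) = A(0) = 1$. For $1 \leq \ell \leq R$, the Taylor series of $\tZ_\ell$ converges at $1/N$, and $4\Delta^2(\ell + \Delta^4)/N \leq 8\epsilon \leq 1/2$. Lemma~\ref{th:formal} and \eqref{eq:Zbound} give
\[
    |[t^\ell] (Z-A)| = \bigg| \sum_{j \geq R} N^{-j} [x^j] \tZ_\ell \bigg| \leq 2^{1-R} e^{C_1(\ell + \Delta^4)}.
\]
For $\ell > R$, Lemma~\ref{th:separation}(i) and Cauchy's inequality give $|[t^\ell](Z-A)| \leq 12^\ell e^{\bigO(n^{2/3})}$. Summing over $\ell$, we get
\[
    |Z(t) - A(t)| \leq 2^{-R} e^{\bigO(n^{2/3})}
    \qquad \text{for } |t| \leq t_0 := e^{-C_1}/24.
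\]

\emph{Continuation to $t=1$.}
Define $\Psi(\zeta) = t (Z_+(t) - A(t))$ with $t = 1/\zeta$. By Lemma~\ref{th:separation}(ii), it is bounded by $e^{\bigO(n^{2/3})}$ on the strip $4/5 \leq \Real\zeta \leq 1/t_0$. By Lemma~\ref{th:separation}(iii) and the last display, it is bounded by $2^{-R} e^{\bigO(n^{2/3})}$ on the right edge of the strip. The three-lines theorem yields
\[
    |Z_+(1) - A(1)| \leq 2^{-t_0 R/5} e^{\bigO(n^{2/3})}.
\]
By Proposition~\ref{th:exact}, $Z_+(1) = Z(1)/2 = F(1) W(\vd)$. Moreover, $1/F(1) \leq e^{\bigO(n^{2/3})}$. For $c$ small enough, there is thus an absolute $c_1 > 0$ such that
\[
    \bigg| W(\vd) - \sum_{j<R} P_j N^{-j} \bigg| \leq e^{-c_1 n/\Delta^2}.
\]

\emph{Other truncations.}
For every $r \geq 1$, the last bound is at most $(r\Delta^2/(c_1 n))^r$. If $r \leq R$, the terms of index $r \leq j < R$ have total size at most $2u_r$. If $r > R$, then $\beta = 16C_1\Delta^2(r + \Delta^4)/N$ is at least $1$, and $u_j \leq 2^{-j}\beta^r$ for $j < r$. So the terms of index $R \leq j < r$ have total size at most $\beta^r$. The theorem follows in both cases.
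\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:regular}]
The form of $P_j$ is given by Lemma~\ref{th:formal}(c). For $n \geq 1/c$, apply Theorem~\ref{th:general} with $\Delta = 1$. For the finitely many other pairs $(n,k)$, the error is at most $(Cr)^r$ by \eqref{eq:Pbound}, and it suffices to increase $C$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{th:conjecture}]
In this proof, constants depend on $m$. Regular graphs exist for all the pairs $(n,k)$ considered, so $W > 0$. Theorem~\ref{th:regular} gives
\[
    \log W = \sum_{1 \leq j < m} L_j(g^2) N^{-j} + \bigO(n^{-m}),
\]
where $L_j = [x^j] \log \sum_i P_i x^i$ has degree at most $j$ in $g^2$. The sum is a linear combination of the terms $g^{2i} N^{-j} = (1/\Lambda - 4)^i N^{-i-j}$ with $i \leq j$. Expand $N^{-i-j}$ in powers of $1/n$, with remainder $\bigO(n^{-m-i})$. Since $n\Lambda \geq 1/2$, the remainders contribute $\bigO(n^{-m})$.

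We are left with finitely many monomials $\Lambda^{-a} n^{-b}$, where $2a \leq b$ and $j \leq b$. Those with $b \geq m$ are $\bigO(\Lambda^{-\lfloor m/2 \rfloor} n^{-m})$, because $a \leq \lfloor m/2 \rfloor + b - m$. Hence
\[
    \frac14 + \log W = \sum_{b<m} \pi_b(1/\Lambda)\, n^{-b} + \bigO \big( \Lambda^{-\lfloor m/2 \rfloor} n^{-m} \big),
\]
where $\pi_b$ is a polynomial of degree at most $b/2$ that does not depend on $m$. Let $n$ tend to infinity with $\lambda$ equal to any fixed rational number in $(0,1)$. Comparison with \eqref{eq:IM} gives $p_j(\Lambda) = \Lambda^j \pi_{j-1}(1/\Lambda)$, and both claims follow. For $m=7$, use $\Lambda = \Theta(k(n-k)/n^2)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{th:optimal}]
(a) Call a sequence $(a_r)$ \emph{small} if $|a_r|^{1/r} = o(r)$. Take $k=1$, so that $N$ is odd and $g^2 = (1-2x)^2/(1-x)$ with $x = 1/N$. Suppose that the error after $r$ terms is always at most $a_r N^{-r}$, with $(a_r)$ small. Then $|P_r| \leq a_r + a_{r+1}$ for all odd $N \geq 3$.

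The polynomial $B_r(x) = (1-x)^r P_r$ has degree at most $2r$. Interpolate it at the points $x_i = 1/(2r+1+2i)$, for $0 \leq i \leq 2r$, which satisfy $|x_i - x_j| \geq 2|i-j|/(7r)^2$. Lagrange's formula gives $|B_r(x)| \leq e^{\bigO(r)} (a_r + a_{r+1})$ on $|x| = 1/r$. So for every fixed $\epsilon > 0$, Cauchy's inequality gives $[x^j] B_r = \bigO_\epsilon((\epsilon r)^{r+j})$ for $j \leq 2r$. It follows that the series $\tilde W(x) = \sum_r x^r B_r(x) (1-x)^{-r}$, which is the asymptotic expansion of $W$, has small coefficients.

On the other hand, $\sg^{(1)}_n = 2^{n/2} \Gamma(N/2+1)/\sqrt\pi$. If $\tilde S(x) = 1 + x/12 + \cdots$ denotes Stirling's series, this gives
\[
    \tilde S(2x) = \tilde W(x) \exp \left( \frac14 + \frac1{2x} + \frac{1-x^2}{2x^2} \log(1-x) \right).
\]
The last factor is analytic at $0$, so $\tilde S$ has small coefficients too. This is false, since $|[x^j] \tilde S| \sim 2(j-1)!/(2\pi)^{j+1}$ for odd $j$ \citep{Bo94}.

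(b) Let $4$ divide $n$. Give degree $n/2 + j$ to half of the vertices and $n/2 - 1 - j$ to the others, with $j$ chosen so that $\Delta = (2j+1)/\sqrt N$ satisfies $\Delta^6 \sim \eta n$. Then $g = 0$ and $\delta_v = \pm\Delta$, so $\sigma_3 = 0$ and $P_1 \sim -\Delta^6/2$ by \eqref{eq:P1}. Theorem~\ref{th:general} with $r=2$ gives $W(\vd) = 1 - \eta/2 + \bigO(\eta^2) + o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{th:interpretation}]
Let $a$ be a positive integer. From \eqref{eq:G}, \eqref{eq:product} and $m_1 = 0$, we get
\[
    G_t \odot \Phi_0^a = \sum_{\text{cores}} \binom ap (tx)^\ell \prod_{v=1}^p m_{\deg v}(x,g,0).
\]
On both sides, the coefficient of $t^\ell$ is a polynomial in $a$. So we may set $a = 1 + 1/x$ and apply Lemma~\ref{th:formal}(b). The last claim holds because $F(t) P_r(t)$ is analytic on $|t| < 1$ and continuous at $1$.
\end{proof}

\subsection{Proofs of Section~\ref{sec:connected}}

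\begin{proof}[Proof of Theorem~\ref{th:connected}]
Each component has at least $k+1$ vertices, so we may assume $n \geq 2k+2$. The proportion $\Pi$ of disconnected graphs satisfies
\[
    \Pi \leq \sum_{k+1 \leq p \leq n/2} \binom np \frac{\sgk_p \sgk_{n-p}}{\sgk_n}.
\]
We claim that, in this sum,
\begin{equation}
\label{eq:split}
    \frac{\sgk_p \sgk_{n-p}}{\sgk_n}
    \leq C \left( \frac{p^p (n-p)^{n-p}}{n^n} \right)^{k/2}
    \leq C \binom np^{-k/2}.
\end{equation}
Only the first inequality needs a proof. By Theorem~\ref{th:regular}, we have $\sgk_p = \Theta(a_p^{p/2})$ for $p \geq k+2$ with $pk$ even, where
\[
    a_p = \binom{p-1}k^2 \frac{k^k (p-1-k)^{p-1-k}}{(p-1)^{p-1}}.
\]
This also holds for $p = k+1$, where both sides equal $1$. For $k \leq 12$, it gives $\sgk_p = \Theta((pk/e)^{pk/2}/k!^p)$, and \eqref{eq:split} follows.

For $k \geq 13$, it suffices to show that $a_p/p^k$ is nondecreasing. Put $j = p-1-k$, $u = k/p$ and $e_j = (1+1/j)^j$, with $e_0 = 1$. Then
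\[
    \frac{a_{p+1}}{a_p} = \frac1{1-u} \cdot \frac{e_j}{e_{p-1}},
\]
and we check that this is at least $e^u \geq (1+1/p)^k$. If $j \leq 1$, then $1/(1-u) \geq 15/2 > e^2$ and $e_j/e_{p-1} \geq 1/e$. If $j \geq 2$, then $u(j+1) \geq 2$. The derivative of $z \log(1+1/z)$ is at most $(z+1)^{-2}$ for $z \geq 1$, so
\[
    \log \frac{e_{p-1}}{e_j} \leq \frac1{j+1} - \frac1p = \frac u{j+1} \leq \frac{u^2}2 \leq -\log(1-u) - u.
\]
This proves \eqref{eq:split}.

Hence $\Pi \leq C \sum_p T_p$ with $T_p = \binom np^{1-k/2}$. For $p+1 \leq n/2$, the ratio $T_{p+1}/T_p = (\frac{p+1}{n-p})^{k/2-1}$ is at most $(1+2/n)^{-k/6}$. If $k \geq n/4$, this is bounded away from $1$. If $k < n/4$, the ratio is at most $2^{-1/2}$ as long as $p+1 \leq n/3$, and the later terms sum to $\bigO(n 2^{-n/24} T_{k+1})$. In both cases $\Pi = \bigO(T_{k+1})$, which is the first claim.

Let $1 \leq r \leq b := (k+1)(k-2)/2$. We have $\binom n{k+1} \geq (\frac n{k+1})^{k+1}$ and $k+1 \leq \min(n/2, 2b)$. Therefore
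\[
    T_{k+1} \leq \left( \frac{k+1}n \right)^b
    \leq \left( \frac{4b}n \right)^r 2^{-b}
    \leq \left( \frac{4r}{n \log 2} \right)^r.
\]
The second claim now follows from Theorem~\ref{th:regular}.
\end{proof}

\section{Conclusion}

A single series counts the regular graphs of every degree with exponential precision. It extends to irregular sequences as long as $\Delta^6/n$ is small. We have not determined the best constant $C$ in \eqref{eq:intro}, nor whether the term $r\Delta^2$ in Theorem~\ref{th:general} is needed, and we have not treated mean degrees outside $[1,n-2]$. The method asks only for an expansion near $t=0$ and a subexponential upper bound, so it may also apply to bipartite graphs and digraphs.

\end{document}
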